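\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\err}{\mathfrak e}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\bL}{\mathbf L}
\newcommand{\pf}{\noindent{\it Proof}.\quad}
\newcommand{\epf}{\hfill$\square$\medskip}
\begin{document}
\title{Relaxation to ground states of nonlinear Schr\"odinger equations without the Fermi golden rule}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a nonlinear Schr\"odinger equation in $\R^3$ with a power $p\in(3,5)$ that is irrational or equal to $4$. The potential has no symmetry and has any number of simple, rationally independent eigenvalues. We prove that small ground states are asymptotically stable, and that small solutions with energy below the first excited level converge to a ground state. No Fermi golden rule is assumed, at any order. The main step shows that a solution close to a ground state has zeros far from the origin, and that the nonlinearity radiates at these zeros.
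\end{abstract}
\tableofcontents

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{Sch}
i\partial_t\psi=H_0\psi+\kappa F(\psi),\qquad F(z)=|z|^{p-1}z,\qquad \psi(0)=\psi_0\in H^1(\R^3),
\end{equation}
where $H_0=-\Delta+V$, $\kappa=\pm1$ and $3<p<5$. The mass and the energy
$\mathcal E[\psi]=\frac12(\psi,H_0\psi)+\frac{\kappa}{p+1}\int|\psi|^{p+1}$ are conserved. Small solutions are therefore global, with $\|\psi(t)\|_{H^1}\le C_0\|\psi_0\|_{H^1}$. Let $e_0<\dots<e_K<0$ be the eigenvalues of $H_0$, with real normalized eigenfunctions $\phi_j$ and $\phi_0>0$. The {\it nonlinear ground states} $Q_n=n\phi_0+O(n^p)$, $(\phi_0,Q_n)=n$, bifurcate from $\phi_0$ and give solutions $e^{-iEt}Q_n$.

For the linear equation, a superposition of bound states oscillates forever. The nonlinearity is expected to destroy it, by sending the excited components to infinity as radiation. The basic problem is to prove that this always happens.

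We recall what is known. For $K=0$, ground states are asymptotically stable and small solutions converge to them \cite{SW1,PW,GNT}. For $K=1$ and a cubic nonlinearity, small solutions were classified in \cite{TY,SW2}. For $K\ge2$, under restrictions on the position of the eigenvalues, Tsai \cite{Ts} treated data with a non-negligible ground state component, and Nakanishi, Phan and Tsai \cite{NPT} treated data near the first excited state. Resonances of higher order were handled in \cite{GS,Cu}. Finally, Cuccagna and Maeda \cite{CM1,CM2} classified all small $H^1$ solutions for smooth nonlinearities and rationally independent eigenvalues.

All these results with $K\ge1$ assume a {\it Fermi golden rule}, a condition going back to Sigal \cite{Si}. It says that certain functions, built recursively from the $\phi_j$ and resolvents of $H_0$, have distorted Fourier transforms that do not vanish on certain spheres. It cannot be read off from the eigenvalues. It has been verified for particular models, for instance in \cite{Ma}; see the survey \cite{CM3}.

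Our goal is to remove this hypothesis from the problem of relaxation to ground states. The classical coefficients are allowed to vanish. We use instead that $F$ is not smooth at $0$. Excited components decay more slowly in space than the ground state, so however small they are, they cancel it somewhere. At the resulting zeros $F(\psi)$ is singular and emits waves of high frequency.

There are three difficulties. First, if the zeros lie at distance $R\gg1$, the emitted wave has size about $e^{-pR}$, and it must be separated from much larger terms. Second, the far field may be dominated by nonlinear harmonics, whose coefficients can cancel to any order, and its zeros can be degenerate. Third, waves emitted at different zeros may cancel. We resolve the last point with narrow beams of speed slightly less than $R$, aimed so that only one zero contributes.

We make the following assumptions.

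\medskip\noindent{\bf Assumption A0.} $V\in C_c^\infty(\R^3)$ is real, and zero is neither an eigenvalue nor a resonance of $H_0$.

\noindent{\bf Assumption A1.} The eigenvalues $e_0,\dots,e_K$, $K\ge1$, are simple and linearly independent over $\mathbb Z$.

\noindent{\bf Assumption A2.} $p\in(3,5)$ is irrational, or $p=4$.

\medskip
The spectral conditions in A0 and A1 are those of \cite{CM2}.

\begin{theorem}\label{main}
Assume A0--A2 and fix $\delta>0$. There is $n_0>0$ with the following property. Let $0<\|\psi_0\|_{H^1}<n_0$, and suppose that at least one of the conditions
\begin{equation}\label{hyp}
(\psi_0,H_0\psi_0)\le(e_1-\delta)\|\psi_0\|_{L^2}^2,\qquad
\limsup_{t\to\infty}|(\phi_0,\psi(t))|>\delta\|\psi_0\|_{H^1}
\end{equation}
holds. Then there are $n_+>0$, $\psi_+\in H^1$ and a continuous real function $\theta$ such that
\[
\lim_{t\to\infty}\|\psi(t)-e^{i\theta(t)}Q_{n_+}-e^{it\Delta}\psi_+\|_{\dot H^1\cap L^r}=0,\qquad 2<r\le6 .
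\]
\end{theorem}

The first condition holds in an $H^1$ neighborhood of each small ground state, so these are asymptotically stable. The theorem does not cover $p=3$. It gives neither a rate nor convergence in $L^2$, and it does not classify the solutions whose ground state component is eventually below $\delta\|\psi_0\|_{H^1}$.

Put $D=i\partial_t$. The function $u=\psi/\|\psi_0\|_{H^1}$ solves
\begin{equation}\label{geq}
Du=H_0u+gF(u),\qquad \sup_t\|u(t)\|_{H^1}\le C_0,
\end{equation}
with $g\ne0$ small. We write $x_j=(\phi_j,u)$. A function $v\in L^\infty(\R;L^2)$ is {\it nonradiative} if $e^{-it\Delta}v(t)\rightharpoonup0$ as $t\to\pm\infty$. Theorem \ref{main} follows from a rigidity statement.

\begin{theorem}\label{rigid}
Assume A0--A2 and fix $\delta>0$. If $|g|\neq0$ is small enough, every nonradiative solution of \eqref{geq} with $\sup_t|x_0(t)|\ge\delta$ is a ground state standing wave.
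\end{theorem}

The reduction of asymptotic stability to rigidity follows Martel and Merle \cite{MM}. The use of forward and backward Duhamel formulas together is due to Tao \cite{Ta1,Ta2}. Our expansion in \S5 is a relative of the refined profile of \cite{CM2}. That singular sources radiate is a known principle for the Helmholtz equation \cite{BPS,CV}. The generation of arbitrarily high frequencies was used to prove global attraction for point nonlinearities in \cite{KK}.

The paper is organized as follows. In \S2 we collect linear estimates. In \S3 we show that limits of solutions are nonradiative. In \S4 we exclude nonradiative solutions in which the ground state and an excited state have comparable size. In \S5 we expand a nonradiative solution near a ground state and find its far field, and in \S6 we bound its high frequencies. In \S7, the core of the proof, we show that this far field radiates. The theorems are proved in \S8.

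\section{Linear analysis}

By scaling, $e_0=-1$. Let $\lambda_j=e_j+1\in(0,1)$ for $j\ge1$, and write $r=|x|$, $\omega=x/r$. Fix an even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $P_c$ and $P_d$ be the continuous and discrete spectral projections of $H_0$.

Fix $q=p+1$ and $a\in(3/p,1)$. With $B_j$, $j\in\mathbb Z^3$, the unit cubes, set
\[
\|f\|_{Y_b}=\sup_j\bk j^b\|f\|_{L^q(B_j)},\quad
\|f\|_{Z_b}=\sum_j\bk j^b\|f\|_{L^{q'}(B_j)},\quad
\|f\|_{X_b}=\|e^{br}f\|_{L^\infty},
\]
and $Y=Y_0$, $Z=Z_0$. The subscript $ul$ means uniformly local in time. By H\"older and Sobolev,
\begin{equation}\label{NL}
\|F'(u)f\|_{Z_b}\les\|u\|_Y^{p-3}\|u\|_{H^1}^2\|f\|_{Y_b},\qquad \|F(f)\|_Z\les\|f\|_{Y_a}^p .
\end{equation}

\subsection{Decay estimates}

We use the Strichartz and local smoothing estimates for $e^{it\Delta}$, and asymptotic completeness for $H_0$. The $L^{q'}\to L^q$ and $L^1\to L^\infty$ decay estimates of \cite{JSS} give
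\begin{equation}\label{disp}
\|e^{it\Delta}\|_{Z\to Y}+\|e^{-itH_0}P_c\|_{Z\to Y}\les\alpha(t):=\min(|t|^{-\frac32+\frac3q},|t|^{-\frac32})\in L^1(\R).
\end{equation}
By \cite{JK}, for $\nu$ positive and bounded away from $0$,
\begin{equation}\label{JK}
\|\bk x^{-N-1}\partial_\nu^N(H_0-\nu\mp i0)^{-1}\bk x^{-N-1}\|_{L^2\to L^2}\les\nu^{-(N+1)/2}.
\end{equation}
Let $\mathbf Rf(t)=-i\int_{-\infty}^te^{-i(t-s)H_0}P_cf(s)\,ds$.

\begin{lemma}\label{T}
Fix $c>0$ and $N$. For $M$ large, $\mathbf T=(1-\chi(D/c))\mathbf R$ is a convolution in time whose kernel has norm $\les\alpha(t)\bk t^{-N}$ from $Z_M$ to $Y_{-M}$.
\end{lemma}

\pf Split $e^{-itH_0}P_c=K_1+K_2$, with $K_1=\chi(2H_0/c)e^{-itH_0}P_c$. Since $1-\chi(D/c)$ annihilates $K_1$, we may replace $1_{t>0}K_1$ by $-1_{t<0}K_1$. The first form gives rapid decay as $t\to-\infty$, the second as $t\to+\infty$. By \eqref{JK}, $K_2$ decays to any order between weighted $L^2$ spaces. Interpolate this with its $L^1\to L^\infty$ bound. \epf

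\subsection{Nonradiative waves}

Let $v$ be nonradiative and $(D+\Delta)v=S\in L^\infty Z$. By asymptotic completeness, also $e^{itH_0}P_cv\rightharpoonup0$. Duhamel's formula gives, for $\varphi\in Z\cap L^2$,
\begin{equation}\label{nr}
P_cv=\mathbf R(S-Vv),\quad \int(e^{it\Delta}\varphi,S)\,dt=0,\quad \int(e^{-itH_0}P_c\varphi,S-Vv)\,dt=0 .
\end{equation}

\begin{lemma}\label{two}
Let $I=[0,\infty)$ or $\R$, $v\in L^\infty(I;L^2)$ and $(D+\Delta)v=S\in L^2_{ul}Z$. Then $v=v_h+\mathcal TS$, where $v_h\in L^2L^6$, and $v_h=0$ if $v$ is nonradiative. The operator $\mathcal T$ is bounded
\[
L^\infty Z_b\to L^\infty Y_b,\qquad L^2_{ul}Z_b\to L^2_{ul}Y_b\quad(0\le b<1),\qquad L^2L^{6/5}\to L^2L^6 .
\]
The first bound is uniform if the weight $\bk j$ is replaced by $\min(\bk j,N)$.
\end{lemma}

\pf By \eqref{disp}, $e^{-it\Delta}v$ has weak limits $v_\pm$ at the ends of $I$. Divide $\R^3$ into six cones about the directions $\theta$ of the coordinate half-axes. Let $\Pi_\theta$ be the multiplier $1_{\xi\cdot\theta>0}$. On the cone of $\theta$ we use
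\[
v=\Pi_\theta\Big[e^{it\Delta}v_++i\int_{s>t}e^{i(t-s)\Delta}S\,ds\Big]+\Pi_{-\theta}\Big[e^{it\Delta}v_--i\int_{s<t}e^{i(t-s)\Delta}S\,ds\Big].
\]
This defines $v_h$ and $\mathcal T$, and the $L^2L^6$ bounds are the endpoint Strichartz estimates.

Each kernel is a two-dimensional free kernel times a one-dimensional oscillatory integral over a half-line. By van der Corput's lemma the latter is $O(|t-s|^{-1/2})$. So the norm from $L^{q'}(B_{j'})$ to $L^q(B_j)$ is $\les\alpha(t-s)$. If $B_j$ meets the cone, $|j|$ is large and $|j'|\le|j|/4$, the one-dimensional phase has derivative of size $\ges|j|$. The norm is then also $\les|j|^{-1}|t-s|^{-1+2/q}$, and $\les |j|^{-1}|t-s|^{-1}$. Combining these bounds gives $|j|^{-b}$ times an integrable decreasing function of $|t-s|$. \epf

\subsection{Far field of a localized source}

Let $G_k$ be convolution with $e^{-kr}/4\pi r$, and $\Gamma_kf(\omega)=\int e^{k\omega\cdot x}f\,dx$. If $f\in X_b$ and $0\le\Re k<b$, then
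\begin{equation}\label{far}
G_kf=(4\pi r)^{-1}e^{-kr}\big(\Gamma_kf(\omega)+O(r^{-1}\|f\|_{X_b})\big).
\end{equation}
For real $\nu\neq0$ put $k=\sqrt{-\nu}$, with $k=-i\sqrt\nu$ if $\nu>0$. The outgoing inverse of $-D-\Delta$ on exponential polynomials is $\G(t^le^{-i\nu t}f)=(i\partial_\nu)^l(e^{-i\nu t}G_kf)$.

\begin{lemma}\label{PW}
Let $k\in\C\setminus\{0\}$, $|\Re k|<b'<b$, $f\in X_b$ and $\Gamma_kf=0$. Then $\|G_kf\|_{X_{b'}}\les\|f\|_{X_b}$, locally uniformly in $k$.
\end{lemma}

\pf The function $\hat f$ is holomorphic in the tube $|\Im\xi|<b$. The smooth quadric $\xi\cdot\xi=-k^2$ meets the tube in a connected set, namely a union of $SO(3)$ orbits indexed by $|\Im\xi|\in[|\Re k|,b)$. As $\hat f$ vanishes on its maximal totally real sphere $ikS^2$, it vanishes on this set. So $\hat v=\hat f/(\xi\cdot\xi+k^2)$ is holomorphic. The quotient of a holomorphic function by a fixed polynomial, when holomorphic, is bounded at each point by the supremum of the numerator on a small ball \cite[\S7.3]{Ho}. Shifting contours and using elliptic regularity gives $v\in X_{b'}$. Then $G_kf=G_k(-\Delta+k^2)v=v$. \epf

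The next lemma controls cancellations in the far field.

\begin{lemma}\label{tame}
Let $\nu(\gamma)$ be real analytic, with $\nu(0)>-1$ and $\nu(0)\ne0$. Let $f_1,\dots,f_L$ be products of $e^{-i\nu t}$ and polynomials in $t$, with coefficients analytic in $\gamma$ with values in $X_b$. Let $1<b'<b$. For small real $\gamma$ and every $f=\sum c_if_i$ we can write
\[
f=e^{-i\nu t}\sum_lt^l\tilde f_l+(-D-\Delta)v,\qquad v=e^{-i\nu t}\sum_lt^lv_l,
\]
with $\|v_l\|_{X_{b'}}+\|\tilde f_l\|_{X_{b'}}\les|c|$ and $\|\tilde f_l\|_{X_{b'}}\les\|\Gamma_k\tilde f_l\|_{L^2(S^2)}$. The constants do not depend on $\gamma$ or $c$.
\end{lemma}

\pf First let the polynomials be constant, and drop $e^{-i\nu t}$. By Rellich's theorem, the analytic Hermitian matrix $(\Gamma_kf_i,\Gamma_kf_j)$ has an analytic orthonormal eigenbasis. So we may assume that the $\Gamma_kf_i$ are orthogonal for real $\gamma$. If $\Gamma_kf_i\equiv0$, then $G_kf_i$ is analytic with values in $X_{b'}$ by Lemma \ref{PW}.

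Otherwise $\Gamma_kf_i$ vanishes at $\gamma=0$ to a finite order $N_i$. If $N_i\ge1$, Lemma \ref{PW} gives $f_i(0)=(-\Delta+k(0)^2)v$. Then $f_i-(-\Delta+k^2)v$ is divisible by $\gamma$ and has the same far field as $f_i$. After $N_i$ such steps, each with a small loss in $b$,
\[
f_i=(-\Delta+k^2)v_i+\gamma^{N_i}\tilde f_i(\gamma).
\]
The $\Gamma_k\tilde f_i(\gamma)$ are orthogonal and bounded below in norm, which gives the claim.

In general, apply this to the coefficient of the highest power $t^l$ and subtract $(-D-\Delta)(t^le^{-i\nu t}v_l)$. This changes the coefficient of $t^{l-1}$ by a combination of finitely many analytic functions. Continue downward in $l$. \epf

\section{Limits of small solutions}

\begin{proposition}\label{cpt}
Let $|g|$ be small.

(i) If $u$ solves \eqref{geq} for $t\ge0$, then $e^{-it\Delta}u(t)\rightharpoonup u_+$ in $H^1$, and $\nabla(u(t)-e^{it\Delta}u_+)$ is precompact in $L^2$. Every weak limit of translates $u(t_n+\cdot)$, $t_n\to\infty$, is a nonradiative solution of \eqref{geq}.

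(ii) The values $\nabla u(t)$ of all nonradiative solutions of \eqref{geq}, for all small $g$, form a precompact set in $L^2$.
\end{proposition}

\pf The source $Vu+gF(u)$ is bounded in $Z$, so $u_+$ exists by \eqref{disp}. For a Schwartz function $\varphi$, the pairing $(e^{it\Delta}\varphi,u(t_n+t))$ differs by $O(|t|^{-1/2})$ from $(e^{-it_n\Delta}\varphi,u_+)$ if $t>0$, and from $(e^{-it_n\Delta}\varphi,u(0))$ if $t<0$. Both tend to $0$ with $n$. So the limits are nonradiative. They solve \eqref{geq} by local compactness.

Let $v=\partial_iu$, which is in $L^2_{ul}Y$ by the Strichartz estimates. Its source is $S=\partial_i(Vu)+gF'(u)v$. The operator $gF'(u)$ has norm $O(g)$ from $Y_b$ to $Z_b$ and from $L^6$ to $L^{6/5}$. We solve the identity of Lemma \ref{two} for $v$ by a Neumann series. This gives $S=S_1+S_2$, with $S_1\in L^2L^{6/5}$ and $S_2$ bounded in $L^2_{ul}Z_a$. In case (ii), $S_1=0$.

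Let $w_n=v(t_n)-e^{it_n\Delta}\partial_iu_+$ with $t_n\to\infty$ in case (i). In case (ii) let $w_n=\partial_iu_n(t_n)$. Fix $T$. The Duhamel integrals of $S_2$ over intervals of length $T$ adjacent to $t_n$ are precompact in $L^2$. Indeed $S_2$ is tight in space, and by local smoothing and the Strichartz estimates, $h_n\rightharpoonup0$ implies $e^{is\Delta}h_n\to0$ in $L^2_{loc}(\R;L^q_{loc})$. Hence, modulo precompact sequences,
\[
w_n\equiv f_n^+\equiv f_n^-+e^{it_n\Delta}v' .
\]
Here $f_n^\pm$ are the Duhamel integrals of $S_2$ over $\pm(s-t_n)\ge T$, and $v'\in L^2$ is fixed and vanishes in case (ii).

Let $A=1-\chi(|\nabla|/c)$. For $|t|\ge1$ the kernel of $Ae^{it\Delta}$ is $O(|t|^{-3/2}\min(1,\bk{x-x'}/|t|))$. Therefore
\[
|(f_n^+,Af_{n'}^-)|\les_c\int_T^\infty\!\!\int_T^\infty(s+s')^{-\frac32-a}\,ds\,ds'\les T^{\frac12-a}\quad\text{for all }n,n'.
\]
The same bound holds for the weak limits of $f_n^\pm$. In case (i), $(f_n^+,Ae^{it_n\Delta}v')\to0$ because $e^{-it_n\Delta}f_n^+\rightharpoonup0$. So if $w_n\rightharpoonup w$, then $\limsup(w_n-w,A(w_n-w))\les_cT^{1/2-a}$. Also $\|(1-A)w_n\|_{L^2}\les c$. As $a>\frac12$, we conclude by letting $T\to\infty$ and then $c\to0$. \epf

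\section{Radiating away from bound states}

\begin{proposition}\label{mixed}
For nonradiative solutions of \eqref{geq}, $\sup_t|x_0(t)x_j(t)|\to0$ uniformly as $g\to0$, for each $j\ge1$.
\end{proposition}

\pf By \eqref{nr}, $\|P_cu\|_{L^\infty Y}\les|g|$, and $Dx_j=e_jx_j+O(g)$. If the claim fails, a limit of translates is a linear solution $u=\sum c_je^{-ie_jt}\phi_j$ with $c_0c_J\ne0$, where $J\ge1$ is the largest index present. By \eqref{NL}, \eqref{disp} and \eqref{nr},
\begin{equation}\label{orth}
\int(e^{-itH_0}P_c\varphi,F(u))\,dt=0,\qquad\varphi\in Z\cap L^2 .
\end{equation}
This is invariant under time translation. By A1 and Kronecker's theorem it holds for every choice of the phases of the $c_j$. We take the $c_j$ real.

\medskip\noindent{\bf Step 1.} We find signs and a point $x_*$ with $u(0,x_*)=0$, $\nabla u(0,x_*)\ne0$ and $\partial_tu(0,x_*)\ne0$.

A nonzero eigenfunction has a nonzero far field, by Lemma \ref{PW}, separation of variables outside $\mathop{\rm supp}V$, and unique continuation. So $|c_J\phi_J|-\sum_{j<J}|c_j\phi_j|$ is positive far out in some direction. It is negative at the zeros of $\phi_J$. Take a boundary point of the set where it is positive, and choose the signs so that $u(0)$ agrees with it at that point. Then $u(0)$ is positive at points arbitrarily close by. At the point itself,
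\[
u=0,\qquad Du=-\Delta u=\sum_{j<J}(e_J-e_j)|c_j\phi_j|>0 .
\]
If $\nabla u=0$ there, then $u(0)$ is strictly concave in some direction. A line in this direction through a nearby positive point contains simple zeros. This gives $x_*$.

\medskip\noindent{\bf Step 2.} Let $0\le\vartheta\in C_c^\infty(1,2)$, $\vartheta\neq0$, and let $\Phi=\mu^{-3}e^{-itH_0}\vartheta(H_0/\mu^2)\delta_{x_*}$ with $\mu\to\infty$. The standard kernel bounds for smooth functions of $H_0/\mu^2$, and \cite{JSS}, give
\begin{equation}\label{Phi}
|\Phi|\les\bk{\mu^2t}^{N'}\bk{\mu(x-x_*)}^{-N},\qquad|\Phi|\les\bk{\mu^2t}^{-3/2},
\end{equation}
for every $N$ and some $N'=N'(N)$. For each $l$, $\Phi=(\mu^{-2}D)^l\Phi_l$ with $\Phi_l$ of the same form. After parabolic rescaling about $(0,x_*)$, $\Phi$ converges to the corresponding free wave. Fix a small $\varepsilon>0$, and split \eqref{orth} smoothly at $|t|\sim\mu^{-2+\varepsilon}$ and $|t|\sim\mu^{-1+\varepsilon}$.

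In the first region $\Phi$ is negligible unless $|x-x_*|\le\mu^{-1/2}$. Use the coordinates $t'=\mu^2t$, $s'=\mu^2u(0,x)$, and $\mu$ times two tangential coordinates. Then $\mu^2u\to s'+ict'$ with $c\ne0$ real, and $|\partial_{t'}^lF(\mu^2u)|\les(|s'|+|t'|)^{p-l}$. Where $|s'|+|t'|\ge1$ we integrate by parts many times in $t'$. By dominated convergence, the contribution is $\mu^{-2p-6}$ times a quantity converging to a nonzero multiple of
\[
\int\vartheta(\xi_1^2)\hat F(0,-\xi_1^2/c)\,d\xi_1 .
\]
Here $\hat F$ is the Fourier transform on $\R^2=\C$. Away from $0$ it equals $C_p|\zeta|^{-p-3}\zeta$, with $C_p\ne0$ because $F$ is not a polynomial. So the limit is nonzero.

\medskip\noindent{\bf Step 3.} The other regions contribute $o(\mu^{-2p-6})$. The set $|x|\ge\mu^{\varepsilon/2}$ is negligible since $u$ decays exponentially. On its complement, the times $|t|\ges\mu^{-1+\varepsilon}$ are negligible by \eqref{JK}.

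For the middle region fix $x$. The nonzero exponential sums with frequencies $e_j$ form a compact family up to scalars. So near $t=0$, $u(\cdot,x)$ is a polynomial of bounded degree times a function with bounded logarithmic derivative. Let $\ell=\mu^{-2+\varepsilon/2}$. At distance $\ge\ell$ from the complex zeros, $|\partial_t^lF(u)|\les\ell^{-l}$, and this part is negligible by integration by parts.

The remaining times have measure $O(\ell)$, and at them $|u|\les\ell|\partial_tu|+\ell^2$. Write $\partial_tu(0,x)=ic(x)$, with $c(x)$ real. Then $\Im u=c(x)t+O(t^2)$ and $|\partial_tu|\les|c(x)|+|t|$. As $|t|\gg\ell$, we get $|c(x)|\les|t|$, and so $|u|\les\ell|t|$. By \eqref{Phi} the contribution is
\[
\les\mu^{3\varepsilon/2}\,\ell^{p+1}\mu^{-3}\mu^{(-1+\varepsilon)(p-3/2)}\les\mu^{-3p-7/2+C\varepsilon}=o(\mu^{-2p-6}).
\]
This contradicts \eqref{orth}. \epf

\section{Expansion and main terms}

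In \S\S5--6, $u$ is a member of a sequence of nonradiative solutions of \eqref{geq} with
\begin{equation}\label{near}
g\to0,\qquad|x_0(t)|\ge\delta/2,\qquad\sup_t|x_j(t)|\to0\quad(j\ge1).
\end{equation}
We drop the index and pass to subsequences freely. All constants are uniform along the sequence.

We fix a small $\eta>0$, depending on $V$ and $p$. In the expression $C\eta$, the constant $C$ is independent of $\eta$.

\subsection{Ground states and linearized operator}

Let $Q=Q^\gamma$ and $E=-k_0^2$ solve $H_0Q+\gamma Q^p=EQ$, $(\phi_0,Q)=1$, so that $Q_n=nQ^{\kappa n^{p-1}}$. To construct them, write
\[
Q=\bk x^{-1}e^{-k_0\bk x}\varrho,\qquad Q=-G_{k_0}(VQ+\gamma Q^p).
\]
This equation is analytic in $(\varrho,k_0,\gamma)\in L^\infty\times\C^2$ near the solution $\phi_0$, whose $\varrho$ is bounded above and below. As $e_0$ is simple, the implicit function theorem gives $\varrho$ and $k_0$ as analytic functions of $\gamma$. In particular all real powers of $Q$ are analytic in $\gamma$ in exponentially weighted spaces.

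If $e^{-iEt}(Q+h)$ solves \eqref{geq} with coupling $\gamma$, then $\mathbf h=(h,\bar h)$ solves $D\mathbf h=\bL\mathbf h+\gamma\mathbf N(\mathbf h)$. Here $\mathbf N$ is at least quadratic, and
\[
\bL=\begin{bmatrix}H_0-E&0\\0&E-H_0\end{bmatrix}+\frac{\gamma Q^{p-1}}2\begin{bmatrix}p+1&p-1\\1-p&-1-p\end{bmatrix}.
\]
By A1 the numbers $m\cdot\lambda$, $m\in\mathbb Z^K$, are distinct and different from $\pm1$. We need finitely many of them. Continue $(\tau-\bL)^{-1}$ from $\Im\tau>0$ to small circles about these points. There it is analytic in $\gamma$, by a Neumann series, and it maps $X_1$ to $X_b$ for $b=\min_\pm\Re\sqrt{1\pm m\cdot\lambda}-\eta$.

Inside the circles, the only poles are the simple real eigenvalues $\pm\lambda_j(\gamma)$ and the double eigenvalue $0$. The latter comes from the phase and amplitude of the ground state. Let $\Pi_\gamma$ be the Riesz projection for all these eigenvalues. It has an exponentially decaying kernel, $\Pi_\gamma=P_d+O(\gamma)$, and $e^{-it\bL}\Pi_\gamma=O(\bk t)$.

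\subsection{Expansion}

Give the monomial $z^\alpha\bar z^\beta$, $z\in\C^K$, the weight $w=(\alpha+\beta)\cdot\lambda$ and the index $m=\alpha-\beta$. We solve the equation for $\mathbf h$ as a formal series $\sum z^\alpha\bar z^\beta\mathbf h_{\alpha\beta}(t)$, and keep the terms with $w<2$. The linear terms are the eigenmodes of $\bL$, normalized so that $h=\sum z_je^{-i\lambda_jt}\phi_j$ when $\gamma=0$. At each later step the source is a sum of terms $t^le^{-i\nu t}f$, with $\nu=m\cdot\lambda(\gamma)$. For such a term we take the solution
\[
\mathop{\rm Res}_{\tau=\nu}\ i^ll!\,(\tau-\nu)^{-l-1}e^{-i\tau t}(\tau-\bL)^{-1}f .
\]
Thus $e^{i\nu t}\mathbf h_{\alpha\beta}$ is a polynomial in $t$, with coefficients analytic in $\gamma$.

Let $U=e^{-iEt}(Q+\sum z^\alpha\bar z^\beta h_{\alpha\beta})$. Let $S=e^{-iEt}\sum z^\alpha\bar z^\beta S_{\alpha\beta}$ be the Taylor series of $F(U)$, truncated in the same way. Then $DU=H_0U+\gamma S$, and $U$ is the outgoing solution:
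\begin{equation}\label{out}
U=\G(-VU-\gamma S),\qquad P_cU=\gamma\mathbf TS .
\end{equation}
Here $c$ in Lemma \ref{T} is small compared with the frequencies $\nu_m=E+m\cdot\lambda(\gamma)$, which are bounded away from $0$.

A Taylor coefficient of $F$ of order $l$ is a multiple of $Q^{p-l}$. Also $\Re\sqrt{1\pm m\cdot\lambda}\ge1-w$. By induction,
\begin{equation}\label{wt}
|h_{\alpha\beta}|\les\bk t^Ce^{-(1-w-C\eta)r},\qquad|S_{\alpha\beta}|\les\bk t^Ce^{-(p-w-C\eta)r}.
\end{equation}
Since $p-w>p-2>1$, all sources lie in $X_b$ for a fixed $b>1$. By \eqref{out}, for real $\gamma$ we also have $|h_{\alpha\beta}|\les\bk t^C\bk r^C$.

Fix a {\it base time} $t_0$. By the inverse function theorem there are $\zeta\in\C$ with $|\zeta|\sim1$ and $z=o(1)$ such that $P_du(t_0)=\zeta P_dU(0)$, where $\gamma=g|\zeta|^{p-1}$. From now on $U$ and $S$ denote $\zeta U$ and $F(\zeta)S$, so that $DU=H_0U+gS$. Define
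\[
e^{-y}=\sup_{t_0}\max_j|z_j|^{1/\lambda_j},\qquad\rho=e^{-\lambda_1y},\qquad\err=e^{-(2-C\eta)y},\qquad q_0(t)=\zeta e^{-iEt}Q .
\]
Then $y\to\infty$ and $|z|\le\rho$. The constant $C$ in $\err$ may increase finitely many times.

\begin{lemma}\label{apr}
For all $t_0$ and $t$, $\|u(t_0+t)-q_0(t)\|_Y\les\rho\bk t^2$. In particular, if $y=\infty$ then $u$ is a ground state standing wave.
\end{lemma}

\pf Let $h=u-x_0Q^{g|x_0|^{p-1}}$. It is nonradiative, and $P_dh=O(\rho)$. By \eqref{NL}, $Dx_0-E(g|x_0|^{p-1})x_0$ and $\|(D-H_0)h\|_Z$ are $O(|g|\|h\|_Y)$. So \eqref{nr} gives $\|h\|_{L^\infty Y}\les\rho$. Now integrate the equation for $x_0$. \epf

We assume $y<\infty$ from now on. For $|t|\le e^{\eta y}$ and $r\le3y^2$,
\begin{equation}\label{res}
|F(U)-S|\les\err .
\end{equation}
Indeed, for $r\le y$ each term of $U/q_0$ of weight $w$ is $O(e^{-w(y-r)+C\eta y})$. For $l\ge p$ the Taylor remainder of $F(Q+h)$ of order $l$ is $O(Q^p|h/Q|^l)$, for all $h$. So the error is $\les e^{-pr-2(y-r)+C\eta y}$. For $y\le r\le3y^2$ we have $|U|\les e^{-y+C\eta y}$ and $|S|\les e^{-py+C\eta y}$.

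\subsection{Error estimates}

Let $\tilde u(t)=u(t_0+t)-U(t)$ and $\tilde S(t)=1_{r\le3y^2}F(u(t_0+t))-S(t)$. Set
\begin{gather*}
d=\sup_{t_0,t}\bk t^{-N}\|\tilde u(t)\|_{Y_{-M}},\qquad d_1=\sup_{t_0,t}\bk t^{-N}\|\tilde S(t)\|_{Z_M},\\
d_2=\|1_{r\ge y^2}u\|_{L^\infty Y_a},\qquad d_3=\|1_{y^2/2\le r\le3y^2}u\|_{L^\infty Y}.
\end{gather*}
Choose $N$ so large that the times $|t|\ge e^{\eta y}$ contribute $O(\err)$ to $d$ and $d_1$. Then choose $M$ large. We use
\[
P_\Lambda=\chi((D-E')/\Lambda),
\]
where the center $E'\in[-2,0]$ is arbitrary for now. For $\Lambda\ge10$, $P_\Lambda$ fixes $U$ and $S$.

\begin{proposition}\label{approx}
We have $d+d_1\les\err$, $d_2^p\les\err$, and $d_2\les y^C(\err+d_3)$.
\end{proposition}

\pf For $|t|\le e^{\eta y}$, both $u$ and $U$ are within $\rho e^{C\eta y}$ of $q_0$ in $Y$ on $r\le3y^2$. Hence $d\les\rho^{1/2}$. With \eqref{res} we get, for these $t$,
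\begin{equation}\label{lin}
\|\tilde S-F'(q_0)\tilde u\|_{Z_M}\les\rho^{1/2}\bk t^Nd+\err,\qquad\text{and so}\qquad d_1\les d+\err .
\end{equation}

Let $P=P_{10}$ and $\chi_y=\chi(r/y^2)$. The function $u-\chi_yPu$ is nonradiative, with source
\[
V(1-P)u+g\chi_y(1-P)F(u)-[\Delta,\chi_y]Pu+g(1-\chi_y)F(u).
\]
At time $t_0$ we may replace $u$ and $F(u)$ by $\tilde u$ and $\tilde S$ in the first two terms. In the third, $\nabla Pu$ is $O(d_3)$ in $L^2$ of each cube, by the local energy estimate for $\Delta Pu=-DPu+gPF(u)$. The fourth is absorbed using \eqref{NL} and Lemma \ref{two} with truncated weights. Thus
\[
d_2\les y^C(d+d_1+d_3).
\]
As $d_3\les y^Cd+e^{-y+C\eta y}$, we get $\|1_{r>3y^2}F(u)\|_{L^\infty Z}\les d_2^p\les o(1)d+\err$.

Let $F_{in}=1_{r\le3y^2}F(u)$. By \eqref{nr},
\[
P_cu=g\mathbf TF_{in}+g\mathbf R\chi(D/c)F_{in}+g\mathbf R(F(u)-F_{in}).
\]
Since $\chi(D/c)S=0$ for every base time, $\|\chi(D/c)F_{in}\|_{L^\infty Z}\les d_1$. Subtracting \eqref{out} and using Lemma \ref{T}, we obtain
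\[
\|P_c\tilde u(t)\|_{Y_{-M}}\les|g|\bk t^N(d_1+d_2^p).
\]

Finally, $e^{iEt}\tilde u/\zeta$ solves the linearized equation with a source controlled by \eqref{lin} and $d_2^p$. Its $\Pi_\gamma$ component at $t=0$ is $O(gd)$, because $P_d\tilde u(0)=0$. For $|t|\le e^{\eta y}$ this component is therefore
\[
\les|g|\bk td+|g|\bk t^2(\rho^{1/2}\bk t^Nd+\err+d_2^p).
\]
As $\Pi_\gamma=P_d+O(g)$, the last two bounds give $d\les o(1)d+\err$. \epf

\subsection{Decomposition of $U$}

Write $U=\sum_mU_m$ according to the index. By \eqref{out}, $U_m=\G f_m$, where $f_m$ is a combination of analytic families, with the monomials in $z$ as coefficients up to bounded factors. For $m\cdot\lambda>0$, Lemma \ref{tame} gives
\[
U_m=v_m+\G\tilde f_m,\qquad\tilde f_m=e^{-i\nu_mt}\sum_lt^l\tilde f_{m,l}.
\]
Norms of $\tilde f_{m,l}$ are taken in $X_{b'}$, $b'>1$. Call $m$ {\it slow} if $0<m\cdot\lambda<1$. For such $m$, $k_m=\sqrt{-\nu_m}$ lies in $(0,k_0)$, away from the endpoints.

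Let $T=e^{\eta_1y}$, where $\eta_1>0$ is so small that $T^{4N}\le e^{\eta y}$.

\begin{proposition}\label{dec}
For every $t_0$ and $|t|\le T^2$,
\begin{equation}\label{deco}
u(t_0+t)=1_{r\le y^2}\Big[q_0\big(1+O(\rho^{1/2})\big)+\sum_{m\ {\rm slow}}\G\tilde f_m\Big]+u_e,\qquad\|u_e\|_{Y_a}\les\err .
\end{equation}
The same holds for $P_\Lambda u$, $10\le\Lambda\le y^2$, and in that case also $|u_e|\les\err$ for $r\le y^2$.
\end{proposition}

\pf We first show that $\|\tilde f_{m,l}\|\les\err$ if $\nu_m>0$. Take the free wave
\[
\Phi=\iint e^{i\sqrt\tau\,\omega\cdot x-i\tau t}(\tau-\nu_m)^l\chi((\tau-\nu_m)/c)A(\omega)\,d\omega\,d\tau,
\]
where $c$ is small and $A$ is $\Gamma_k\tilde f_{m,l}$ normalized in $L^2$. By Lemma \ref{tame}, $A$ is bounded in $C^\infty$. So $|\Phi|\les\min(\bk t^{-3/2},\bk x^{N+2}\bk t^{-N-2})$. By \eqref{nr} and Proposition \ref{approx}, the pairing of $\Phi$ with $VU+gS$ is $O(\err)$. Only $\tilde f_m$ contributes to this pairing. It gives a nonzero constant times $\|\Gamma_k\tilde f_{m,l}\|_{L^2}$, up to $O(\sum_{l'>l}\|\tilde f_{m,l'}\|)$. The claim follows by downward induction on $l$.

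The terms $v_m$, the $U_m$ with $m\cdot\lambda<0$, and $U_0-q_0$ are $O(\rho(\bk t+r)^CQ)$. So \eqref{deco} holds on $r\le3y^2$, without the cutoff. The bracket is $O(e^{-cr})$, hence $d_3\les\err$ and $d_2\les\err$. This proves \eqref{deco}. It also holds for $P_\Lambda u$, because $P_\Lambda U=U$ and $P_\Lambda$ has a Schwartz kernel.

For the pointwise bound use $\Delta\tilde u=-D\tilde u+V\tilde u+g\tilde S$ on $r\le2y^2$. By \eqref{res}, $|\tilde S|\les(|u|+|U|)^{p-1}|\tilde u|+\err$ for $|t|\le e^{\eta y}$. The Strichartz estimates give $|u|^{p-1}\in L^1_{ul}L^3$. So $\Delta P_\Lambda\tilde u=O(\err)$ in $L^{q_1}$ of each cube, where $1/q_1=1/3+1/q<2/3$. Now use $W^{2,q_1}\subset L^\infty$. \epf

\subsection{The level at which the tails meet the ground state}

For slow $m$ let $a_m=\sum_lT^l\|\tilde f_{m,l}\|$. Define the level $\sigma$, and for each base time a radius $R$, by
\[
\sigma=\sup_{t_0}\max_ma_m^{k_0/(k_0-k_m)},\qquad e^{-k_0R}=\sigma .
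\]
Then for every $t_0$, $|t|\le T$ and $r\le y^2$,
\begin{equation}\label{tail}
|\G\tilde f_m|\les a_m\bk r^{-1}e^{-k_mr}\le\sigma\bk r^{-1}e^{-k_m(r-R)}.
\end{equation}

\begin{lemma}\label{level}
We have $R\sim y$ and $\err\le\sigma e^{-cy}$. There are a base time and a slow $m$ with $\|\tilde f_{m,0}\|\ges e^{-(k_0-k_m)R}$.
\end{lemma}

\pf Since $a_m\le\rho^{1/2}$, $R\ges y$. Choose $t_0$ and $j$ with $|z_j|\ges e^{-\lambda_jy}$, and let $m$ be the $j$th unit vector. Every monomial of index $m$ contains $z_j$. So $U_m(0)=\zeta z_j(\phi_j+o(1))$, while $v_m(0)=O(|z_j|)$ in $X_{b'}$. As $\phi_j\notin X_{b'}$, evaluation at a suitable fixed point gives $a_m\ges|z_j|$. Now $\lambda_j/(1-\sqrt{|e_j|})=1+\sqrt{|e_j|}$, so
\[
\sigma\ges e^{-(1+\sqrt{|e_1|}+o(1))y}.
\]
Since $|e_1|<1$ and $\eta$ is small, the first two claims follow.

Choose $t_0$ and $m$ for which $\sigma$ is attained up to a factor $2$. Suppose that the largest term of $a_m$ has $l\ge1$. Choose $l$ to maximize $T^{2l}\|\tilde f_{m,l}\|$; this maximum is $\ges Ta_m$. By \eqref{far} and Lemma \ref{tame}, on some unit cube at radius $R$ the coefficient of $t^le^{-i\nu_mt}$ in \eqref{deco} has size $\ges\|\tilde f_{m,l}\|e^{-k_mR}/R$. Here the terms with larger $l$ are smaller by a factor $R^C/T^2$. The frequencies $\nu_m$ are separated, so at some $|t|\le T^2$ the function $u(t_0+t)$ has norm $\ges T\sigma/R$ on that cube.

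On the other hand, by Lemma \ref{apr} the radius for the base time $t_0+t$ is $R+o(1)$. So \eqref{deco} and \eqref{tail} for that base time bound the same norm by $C\sigma/R$. This is a contradiction. \epf

\section{Estimates at high frequency}

The main result of this section says that the high frequency part of $u$ is driven by the shell $r\approx R$.

\begin{proposition}\label{high}
Fix a base time, and take $E'=E$ and $\Lambda=y^{3/2}$. For a large constant $N_1$, let $u_\flat=P_{\Lambda/N_1}u$ and $u_\sharp=(1-P_\Lambda)u$. Then
\begin{gather}
|g|^{-1}\|u_\sharp\|_{L^\infty Y}+\|(1-P_\Lambda)F(u)\|_{L^\infty Z}\les\sigma^py^2,\label{h1}\\
\|1_{r\ge Cy}(1-P_\Lambda)F(u)\|_{L^\infty Z}\les\sigma^pe^{-cy}.\label{h2}
\end{gather}
For $|t|\le y^2$, with time measured from the base time,
\begin{equation}\label{h3}
(D-H_0-gF'(q_0))u_\sharp=g(1-P_\Lambda)F(u_\flat)+O_Z(|g|\sigma^pe^{-cy}).
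\end{equation}
\end{proposition}

We first estimate the source in \eqref{h3}.

\begin{lemma}\label{src}
There is $N_1$ such that, for $C\le\Lambda\le y^2$, every base time, $|t|\le y^2$ and $L\ge0$,
\[
\|1_{|r-R|\ge L}(1-P_\Lambda)F(P_{\Lambda/N_1}u)(t)\|_Z\les\sigma^p(y^2e^{-cL}+e^{-cy}).
\]
\end{lemma}

\pf Let $v=P_{\Lambda/N_1}u$. Times $|t|\ge T$ contribute negligibly to the convolution $P_\Lambda$. For $|t|\le T$ and $r\le R$, Proposition \ref{dec} and \eqref{tail} give $|v/q_0-1|\les e^{-c(R-r)}$. Expand $F(v)$ about $q_0$ to a fixed high order $l$. The remainder is
\[
\les Q^pe^{-cl(R-r)}\les\sigma^pe^{-(R-r)}.
\]
The Taylor polynomial has time spectrum in $|\nu|\le Cl\Lambda/N_1$, so $1-P_\Lambda$ annihilates it if $N_1$ is large. For $r\ge R$ we have $|v|\les\sigma e^{-c(r-R)}+|u_e|$, and $\|F(u_e)\|_Z\les\err^p$ by \eqref{NL}. \epf

\noindent{\it Proof of Proposition \ref{high}}.\quad
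Let $\beta(\Lambda)$ be the distance in $L^\infty Y$ from $u$ to the functions with time spectrum in $[-\Lambda,\Lambda]$. Let $\beta^*(\Lambda)$ be the corresponding distance for $F(u)$ in $L^\infty Z$. By \eqref{nr},
\[
(1-P_{10})u=g(1-P_{10})\big(\mathbf R+(D-H_0)^{-1}P_d\big)F(u).
\]
This operator is a convolution with an integrable kernel from $Z$ to $Y$. Hence $\beta(\Lambda)\les|g|\beta^*(\Lambda)$ for $\Lambda\ge C$.

Let $L(t)$ be the real linear operator obtained by applying $P_{10}$ to the coefficients of $F'(x_0(t)Q^{g|x_0(t)|^{p-1}})$. It shifts time spectra by a bounded amount, up to reflection. With $v=P_{\Lambda/4N_1}u$, write
\begin{equation}\label{split}
F(u)=F(v)+L(u-v)+\int_0^1\big[F'(v+\theta(u-v))-L\big](u-v)\,d\theta .
\end{equation}
By Lemma \ref{apr} and the argument for \eqref{NL}, the bracket has norm $O(e^{-cy})$ from $Y$ to $Z$. With Lemma \ref{src} we get, for $C\le\Lambda\le y^2$,
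\[
\beta^*(\Lambda)\les\sigma^py^2+\beta(\Lambda-C)+e^{-cy}\beta(\Lambda/C).
\]
As $g\to0$, iteration in steps of length $C$ gives
\[
\beta(\Lambda)\les|g|(\sigma^py^2+e^{-c\Lambda})+e^{-cy}\beta(\Lambda/C).
\]
Since $\sigma\ge e^{-2y}$, finitely many further iterations give $\beta^*+\beta/|g|\les\sigma^py^2$ for $y^{5/4}\le\Lambda\le y^2$. This proves \eqref{h1}. Estimate \eqref{h2} follows from \eqref{deco}.

For \eqref{h3}, use \eqref{split} with $v=u_\flat$ and with $F'(q_0)$ in place of $L$, for $|t|\le T$. The multiplier $P_\Lambda$ is even about $E$, so it commutes with $F'(q_0)$. Also $(1-P_\Lambda)(u-u_\flat)=u_\sharp$. \epf

\section{Radiating from a far zero}

Let $R\to\infty$ along a sequence, and write $r=R+s$. We consider finite sums
\begin{equation}\label{w}
w(t,x)=\sum_mc_mA_m(s,\omega)e^{ik_m^2t-k_ms}
\end{equation}
with the following properties. The $k_m$ have distinct positive limits. The $c_m>0$ converge, and at least two of their limits are nonzero. The $A_m$ are holomorphic in a complex neighborhood of fixed width of $[-\log^2R,\log^2R]\times S^2$. They converge uniformly there to nonzero functions of $\omega$ alone.

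Let $\A\Psi=(D+\Delta-W_1)\Psi-W_2\bar\Psi$, with $W_1$ real. The $W_i$ are supported in $\{|t|\le R,\ r\le R/2\}$, and each of their derivatives is $O(e^{-r})$. Let $\Lambda\sim R^{3/2}$.

\begin{proposition}\label{shell}
There is $C_*$ such that, for every $J$ and along a subsequence, there are smooth functions $\Psi$, Schwartz in $x$, with the following properties.

(i) $\A\Psi=O(R^{-J})$, with support in $\{|t|\le R,\ r\le R/2\}$. Moreover $\int\|\Psi\|_{L^\infty}dt\les R^2$, and $|\Psi|\les R^{-J}|t|^{-5/4}$ for $|t|\ge R/4$, $r\le R^{5/4}$.

(ii) On $\Sigma=\{|s|\le J\log R\}$, $P_\Lambda[\chi(t/R)\Psi]=O((R+|t|)^{-N})$ for all $N$.

(iii) $\Re\int_\R\int_\Sigma\chi(t/R)F(w)\bar\Psi\,dx\,dt\ge R^{-C_*}$.
\end{proposition}

The proof uses two lemmas. A quantity is {\it negligible} if it is $O(R^{-N})$ for all $N$.

\subsection{Zeros of exponential sums}

\begin{lemma}\label{zeros}
Let $w(t,s)=\sum c_me^{ik_m^2t-k_ms}$, with $c_m\neq0$ and distinct $k_m>0$. Let $\tilde w(t,s)=\overline{w(\bar t,\bar s)}$.

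(i) The product $w\tilde w$ has no multiple factor near any point of $\C^2$. In particular the real zeros of $w$ are isolated.

(ii) If there are at least two terms, then near some real zero $w$ is a nonvanishing function times $s-\varsigma(t)$, and $\Im\varsigma$ changes sign there on the real axis.
\end{lemma}

\pf (i) We have $iw_t+w_{ss}=0$ and $w(t,\cdot)\not\equiv0$. By uniqueness for the Cauchy problem in $s$, the functions $w$ and $w_s$ cannot both vanish on a curve.

At a zero of $w$, two terms have comparable modulus. So $|\Re s+(k_i+k_j)\Im t|\le C$ for some $i,j$. At a zero of $\tilde w$ the same holds with a minus sign. On a common irreducible curve of zeros, $\Re s$ and $\Im t$ are therefore bounded. Then $e^{s^2-t^2}$ tends to $0$ at infinity on this curve, contrary to the maximum principle.

(ii) We take $s$ real. For $\Im t\ge0$ the smallest $k_m$ dominates when $s$ is large, or when $s$ is bounded below and $\Im t$ is large. For $\Im t\le0$ and $s\to-\infty$ the largest $k_m$ dominates. Since $w(\cdot,s)$ has complex zeros,
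\[
s^*=\sup\{s:\ w(t,s)=0\text{ for some $t$ with }\Im t>0\}
\]
is finite. By Hurwitz's theorem, no limit of real time translates of $w$ vanishes where $\Im t>0$ and $s\ge s^*$. Take such zeros $(t_i,s_i)$ with $s_i\to s^*$, and translate by $\Re t_i$. A subsequence of the translates $w_i$ converges to some $w^*$ with $w^*(0,s^*)=0$.

We claim that $w^*_s(0,s^*)\ne0$. Otherwise the lowest parabolically homogeneous term of $w^*$ at this point is a multiple of $e^{it\partial_s^2}(s-s^*)^l$ with $l\ge2$. For $t\in i\R_+$ this is a rescaled Hermite polynomial, which has a zero with $s>s^*$. By Hurwitz's theorem $w^*$ has a zero with $\Im t>0$ and $s>s^*$, which is impossible.

So in a fixed neighborhood the zeros of $w_i$ are a graph $s=\varsigma_i(t)$. Take a small upper half-disc about $0$ on whose arc $w^*(\cdot,s^*)\ne0$. Suppose that $\Im\varsigma_i\ge0$ on its diameter; the case $\le0$ is symmetric. By the argument principle, the number of solutions of $\varsigma_i(t)=s-i0$ in the half-disc is constant for $s$ near $s^*$. It is positive at $s=s_i$. By (i) it is zero for all but finitely many $s>s^*$. This contradiction shows that $\Im\varsigma_i$ changes sign. \epf

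\subsection{Beams}

Let $R^{0.99}\le\mu=o(R)$ and $\tau=\mu^2$. Let $t_*=O(1)$, $|x_*|=R+O(1)$ and $|\xi|=\mu$. Put
\[
\varphi=\xi\cdot(x-x_*)-\tau(t-t_*),\qquad x'=x-x_*-2\xi(t-t_*).
\]

\begin{lemma}\label{beam}
For $A_0\in C_c^\infty$ and every $J$ there is $\Psi=e^{i\varphi}A+e^{-i\varphi}B$ satisfying (i) and (ii) of Proposition \ref{shell}. Moreover $B=0$ for $r\ge R/2$, and
\begin{equation}\label{class}
|(\mu^{-1}\partial_t)^l\partial_x^\alpha A|\les\bk{x'/\bk t}^{-N}\quad\text{for all }l,\alpha,N .
\end{equation}
For $|t-t_*|\le1$, the difference $A-(e^{i(t-t_*)\Delta}A_0)(x')$ is negligible.
\end{lemma}

\pf In the variables $(t,x')$,
\[
\A\Psi=e^{i\varphi}\big[(D+\Delta-W_1)A-W_2\bar B\big]+e^{-i\varphi}\big[(-2\tau+D-4i\xi\cdot\nabla+\Delta-W_1)B-W_2\bar A\big].
\]
Start with $A=e^{i(t-t_*)\Delta}A_0$ and $B=0$. Suppose that the two brackets $f_1,f_2$ are supported where the $W_i$ are, and obey \eqref{class} with an extra factor $\theta\bk x^{-N}$. Add $f_2/2\tau$ to $B$, and add $i\int_{t_*}^te^{i(t-s)\Delta}f_1\,ds$ to $A$.

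The free flow preserves the $L^2$ form of \eqref{class} as $|t-t_*|$ increases. The weighted norms of $f_1(s)$ are $\les\theta\bk{|x_*+2\xi(s-t_*)|/\bk s}^{-N}$, whose integral is $\les\theta R^{-1/2}$. So the new brackets obey the same bounds with $\theta R^{-1/2}$ in place of $\theta$. Finitely many steps give $\A\Psi=O(R^{-J})$.

The brackets are negligible for $|t-t_*|\le1$, which gives the last claim. For $|t|\ge R$, $A$ is a free wave with $L^1$ norm $O(R^{3/2})$ at $|t|=R$. The dispersive estimate and \eqref{class} give the rest of (i). Property (ii) follows by integration by parts in time, since $\mu+\Lambda\les\tau R^{-1/3}$. \epf

\subsection{Choice of the beam}

We now begin the proof of Proposition \ref{shell}. Choose $\omega_0$ such that no $\lim A_m$ vanishes at $\pm\omega_0$. Let $\mathcal N(s)=\sum c_me^{-k_ms}$.

The numbers $c_me^{-k_ms}$ cross at finitely many values of $s$. Far from these values one term dominates, and $|w|\ges\mathcal N(s)$ for $\omega$ near $\pm\omega_0$. Within bounded distance of one of them, $w$ divided by the value of $\mathcal N$ there converges to a sum as in Lemma \ref{zeros}. We call these finitely many sums the {\it local limits}.

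The local limit at bounded $s$ and $\omega_0$ has at least two terms. Let $(t_\infty,s_\infty)$ be its zero given by Lemma \ref{zeros}(ii); we call it the {\it main zero}. Near it, the Weierstrass preparation theorem gives
\begin{equation}\label{prep}
w=e\cdot(s-\alpha(t,\omega)-ib(t,\omega)),\qquad b=\tilde e\cdot\mathcal P_0(t,\omega).
\end{equation}
Here $e$ and $\tilde e$ are bounded away from $0$, and $\alpha,b,\tilde e$ are real for real arguments. The factor $\mathcal P_0$ is a monic real polynomial in $t-t_\infty$ of odd degree $\ell$. All these functions are holomorphic and bounded on a fixed neighborhood. The constant $C_*$ will depend only on $\ell$ and $p$.

At $(t_\infty,\omega_0)$ the local limits have finitely many other real zeros. They are located at $s=s_\infty+d_i$ with $1\les|d_i|\les\log R$. Near each of them, $w/\mathcal N$ is a nonvanishing function times a monic polynomial $\mathcal W_i$ in $s$. By Lemma \ref{zeros}(i), the discriminant of $\mathcal W_i\tilde{\mathcal W}_i$ is a nonvanishing function times a monic polynomial $\mathcal P_i$ in $t-t_\infty$.

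\medskip\noindent{\bf Step 1. The direction.} Let $\varepsilon_1=10^{-\ell-3}$. On $|\omega-\omega_0|\le R^{-\varepsilon_1}$, replace the coefficients of $\mathcal P_0$ and of the $\mathcal P_i$ by their Taylor polynomials in $\omega$, of fixed high degree. This changes $b$ by $O(R^{-N})$, with $N$ as large as we like, and moves the roots by $O(R^{-2})$. We use the modified $b$ near the main zero.

The squarefree part of the product of these polynomials has a discriminant that is a nonzero polynomial in $\omega$ of bounded degree. So there is a real $\omega_*$ such that it has no zero in the complex ball of radius $cR^{-\varepsilon_1}$ about $\omega_*$. On this ball the distinct roots $t_j(\omega)$ are holomorphic, bounded and never equal. On a smaller ball, by the Cauchy and Harnack inequalities,
\begin{equation}\label{roots}
|\partial_\omega^lt_j|\les R^{l\varepsilon_1},\qquad|\partial_\omega f|\les R^{\varepsilon_1}|f|\log(C/|f|)\quad(f=t_i-t_j).
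\end{equation}
As $\ell$ is odd, $\mathcal P_0$ has a root $t_1(\omega)$ that is real for real $\omega$. Choose $\varepsilon\in\{10^{-2},\dots,10^{-\ell-2}\}$ such that
\begin{equation}\label{gap}
|t_j-t_1|(\omega_*)\notin[R^{-2+\varepsilon},R^{-2+7\varepsilon}]\quad\text{for all roots $t_j$ of }\mathcal P_0 .
\end{equation}
This is possible because there are more intervals than roots.

The modified $w$ vanishes on the surface
\[
\mathcal Z=\{(t_1(\omega),(R+\alpha(t_1(\omega),\omega))\omega)\}.
\]
Let $(t_*,x_*)$ be its point at $\omega_*$. For $\mu\sim R^{1-\varepsilon}$, let $\xi$ be the inward vector of length $\mu$ for which $\varphi|_{\mathcal Z}$ is stationary at this point. By \eqref{roots}, $\xi=-\mu(\omega_*+O(\mu R^{\varepsilon_1-1}))$ and $|(\tau\partial_\tau)^l\xi|\les\mu$. For $|\omega-\omega_*|\les1/R$,
\begin{equation}\label{flat}
|(\tau\partial_\tau)^l\varphi|_{\mathcal Z}|\les(\tau R^{2\varepsilon_1}+\mu R)R^{-2}=o(1),\qquad l\ge0 .
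\end{equation}

\medskip\noindent{\bf Step 2. The speed.} The line $x'=0$ crosses $\Sigma$ twice. The second crossing occurs in the direction $-\omega_0+o(1)$, at time $t_*+R/\mu+o(1)$. First choose $\mu\in(1,2)R^{1-\varepsilon}$ such that
\begin{equation}\label{delay}
\liminf|2\mu(t_*-t_j(\omega_*))/d_i-1|>0\quad\text{for all }i,j .
\end{equation}
This excludes finitely many limits of $\mu/R^{1-\varepsilon}$. Next change $R/\mu$ by a bounded amount, so that at the time of the second crossing no local limit at $-\omega_0$ has a real zero. This is possible by Lemma \ref{zeros}(i), applied after translation in time.

Call the result $\mu_0$, and let $\tau_0=\mu_0^2$. Both properties persist in the window $|\tau/\tau_0-1|\le2R^{-2\varepsilon}$. For such $\tau$, take $\Psi$ from Lemma \ref{beam}. We choose $A_0\ge0$ with $A_0(0)>0$, supported in a ball of small radius $c_0$.

\subsection{The other zeros}

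Where $|w|\ges\mathcal N(s)$, all time derivatives of $F(w)$ are $O(R^{CJ})$. Integration by parts in $t$ gains $\mu/\tau$ at each step, so such regions are negligible in (iii). By \eqref{class}, this covers the second crossing.

At the first crossing $|t-t_*|\le R^{-1/2}$. Taylor expansion of $e^{i(t-t_*)\Delta}$ shows that $A$ is negligible there unless $|x'|\le2c_0$. So only the $c_0$-neighborhoods of $s_\infty$ and of the $s_\infty+d_i$ remain. We separate them with smooth cutoffs in $s$.

Near $s_\infty+d_i$ we have
\[
t-t_*=-(d_i+O(c_0))/2\mu,\qquad|\omega-\omega_*|\les R^{-1}\log R .
\]
By \eqref{roots}, $t_j(\omega)=t_j(\omega_*)+o(1/\mu)$. If $c_0$ is small, \eqref{delay} shows that $t$ is at distance $\ges1/\mu$ from all zeros of the discriminant.

Fix $\omega$. The roots $s_j(t)$ of $\mathcal W_i\tilde{\mathcal W}_i$ are holomorphic on a $c/\mu$-neighborhood of this time interval. Their differences are bounded, and are $\ges R^{-C}$. By H\"older continuity of roots, they oscillate by $O(\mu^{-c})$ there. Cauchy's estimates give, for $l\ge1$,
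\[
|\partial_t^ls_j|\les\mu^{l-c},\qquad|\partial_t^l(s_j-s_{j'})|\les(\mu\log R)^l|s_j-s_{j'}| .
\]

Take a partition of unity, made of smooth functions of the ratios $|s-s_j|/|s-s_{j'}|$, such that $|s-s_j|\les|s-s_{j'}|$ for all $j'$ on the $j$th piece. On that piece use the vector field $X=\partial_t+\Re s_j'(t)\,\partial_s$. Since $s$ is real and $\bar s_j$ is also a root,
\[
|X^l(s-s_{j'})|\les(\mu\log R)^l\big(|s_j-s_{j'}|+|\bar s_j-s_{j'}|\big)\les(\mu\log R)^l|s-s_{j'}| .
\]
So each $X$ costs at most $\mu\log R$ when applied to $F(w)$, to $A$, or to the cutoffs. On the other hand $X\varphi=-\tau(1+o(1))$ and $|X^l\varphi|\les\tau\mu^{l-1}$. Integration by parts along $X$ shows that these zeros contribute negligibly.

\subsection{The main zero}

Let $I(\tau)$ be the remaining part of the integral in (iii). On its support, $|t-t_*|\les1/\mu$, $|\omega-\omega_*|\les1/R$ and $|b|\les1/\mu$. Substitute $s=\alpha+s'$. By \eqref{prep},
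\[
I(\tau)=\iiint\mathfrak a(t,s',\omega)F(s'-ib)e^{-i(\xi\cdot\omega)s'}e^{-i\varphi_0}\,ds'\,dt\,R^2d\omega,
\]
where $\mathfrak a=F(e)\bar A(r/R)^2$ times the cutoffs, and $\varphi_0=\varphi|_{s'=0}$. Each $\partial_t$ costs $\mu$ on $\mathfrak a$, and $\partial_{s'}$ and $\tau\partial_\tau$ cost $O(1)$. Also
\begin{equation}\label{phase}
\varphi_0=\varphi|_{\mathcal Z}-(t-t_1(\omega))(\tau+O(\mu)).
\end{equation}

Suppose first that $p$ is irrational. For $k\ne0$,
\[
\int(s^2+b^2)^{\frac{p-1}2}e^{-iks}\,ds=C_p|b/k|^{p/2}K_{p/2}(|bk|)=|k|^{-p}E_0(b^2k^2)+|b|^pE_1(b^2k^2).
\]
Here $K_{p/2}$ is the modified Bessel function, $E_0$ and $E_1$ are entire, and $E_1(0)\ne0$ because $p$ is not odd. Applying $i\partial_k-ib$ gives the transform of $F(s-ib)$. Its singular part is $-ib|b|^p(E_1(0)+O(bk))$.

Only $|k|\sim\mu$ matters, as $\mathfrak a$ is smooth in $s'$. So, up to a negligible error, the $s'$ integral equals
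\[
\mathfrak a_0+b|b|^p\mathfrak a_1,\qquad\mathfrak a_1=-iE_1(0)\mathfrak a(t,0,\omega)+O(\mu|b|),
\]
where $\mathfrak a_0$ and $\mathfrak a_1$ obey the same bounds as $\mathfrak a$. The term $\mathfrak a_0$ is negligible, by integration by parts in $t$.

Average $I(\tau)$ over the window, with the weight $\chi(R^{2\varepsilon}(\tau/\tau_0-1))$, and put $t'=\tau_0(t-t_1(\omega))$. By \eqref{flat} and \eqref{phase}, integration by parts in $\tau$ lets us insert the cutoff $\chi(t'/R^{3\varepsilon})$ with negligible error.

By \eqref{gap} and \eqref{roots}, each root of $\mathcal P_0$ has either $|t'|\les R^{-\varepsilon}$ or $|t'|\ges R^{5\varepsilon}$. Let $\ell'\ge1$ be the number of the former, with multiplicity. On the support of the cutoff,
\[
b=\beta e_2(t',\omega)\prod_{j\le\ell'}(t'-t_j'),\qquad t_j'\to0,\quad e_2\to1,\quad|\partial_{t'}^le_2|\les R^{-5\varepsilon l},
\]
where $\beta$ is a real constant with $|\beta|\ges\tau_0^{-\ell}$. Moreover $e^{-i\varphi_0}\to e^{it'}$, and $x'=R(\omega-\omega_*)+o(1)$ for bounded $t'$. We integrate by parts in $t'$ on $|t'|\ge1$ and use dominated convergence. The average of $I$, divided by $\tau_0^{-1}\beta|\beta|^p$, converges to a nonzero multiple of
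\[
\int_{x'\perp\omega_0}A_0\,dx'\cdot\int t^{\ell'}|t|^{\ell'p}e^{it}\,dt ,
\]
where the last integral is oscillatory. It is nonzero, since $t^{\ell'}|t|^{\ell'p}$ is homogeneous, has a parity, and is not a polynomial.

If $p=4$, the expansion of $K_2$ gives the same formulas with $b^5\log|b|$ in place of $b|b|^p$. After rescaling, the term containing $\log|\beta e_2|$ is smooth in $t'$, and is negligible relative to $\beta^5/\tau_0$. The limit is then $\int t^{5\ell'}\log|t|\,e^{it}\,dt\ne0$.

In both cases $|I(\tau)|\ges R^{-2-2\ell(p+1)}$ for some $\tau$ in the window. Multiplying $A_0$ by a constant phase gives (iii), with $C_*=3+2\ell(p+1)$. This proves Proposition \ref{shell}. \epf

\section{Converging to a ground state}

\noindent{\it Proof of Theorem \ref{rigid}}.\quad
Suppose there is a sequence of counterexamples with $g\to0$. We have $P_cu\to0$ in $L^\infty Y$, hence in $L^\infty\dot H^1$ by Proposition \ref{cpt}(ii). Conservation of energy shows that $\sum|e_j||x_j(t)|^2$ is constant up to $o(1)$, and so is at least $\delta^2-o(1)$. Proposition \ref{mixed} and continuity in $t$ give \eqref{near}. By Lemma \ref{apr}, $y<\infty$.

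Take the base time from Lemma \ref{level} as the origin of time. In \eqref{deco} the terms with $l\ge1$ are smaller than $\sigma$ by a factor $R^C/T$, for $|t|\le2R$ and $|s|\le J\log R$. Restricting the sources $\tilde f_{m,0}$ and $VQ+\gamma Q^p$ to $r\le R/2$ causes a relative error $O(e^{-cR})$. After this restriction, the kernel of $G_k$ shows that $re^{kr}G_kf$ is holomorphic in $(s,\omega)$ on the neighborhood required in \S7. It converges uniformly there to $\lim\Gamma_kf/4\pi$. By Lemma \ref{tame}, this limit is nonzero for $f=\tilde f_{m,0}/\|\tilde f_{m,0}\|$. Therefore, in this region,
\begin{equation}\label{uw}
u_\flat=(\sigma/R)\big(w+O(e^{-cy})\big),
\end{equation}
where $w$ has the form \eqref{w}. The ground state gives a term with $c_0=1$. The slow indices give $c_m=\|\tilde f_{m,0}\|e^{(k_0-k_m)R}\le1$; we discard those that vanish. By Lemma \ref{level}, one of them is $\ges1$.

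Define $W_1$ and $W_2$ by cutting off $V+gF'(q_0)$ smoothly, without changing it on $\{|t|\le R/2,\ r\le R/4\}$. Take $\Psi$ from Proposition \ref{shell}. The operator $\A$ is symmetric for the real $L^2$ pairing. Since $u_\sharp$ is nonradiative and $\Psi$ is a free wave for $|t|\ge R$, there are no boundary terms. By (i) and \eqref{h1},
\[
\Re\iint\A u_\sharp\,\bar\Psi=\Re\iint u_\sharp\,\overline{\A\Psi}=O(|g|\sigma^pR^{C-J}).
\]
Here and below $C$ and $c$ do not depend on $J$.

We evaluate the left side. By (i), \eqref{h1} and \eqref{h2}, the times $|t|\ge R/4$ contribute $O(|g|\sigma^pR^{C-J})$. For the other times we use \eqref{h3}; the cutoff of the potentials causes an error $O(|g|\sigma^pe^{-cy})$. By Lemma \ref{src}, the complement of $\Sigma$ contributes $O(|g|\sigma^pR^{C-cJ})$. On $\Sigma$ we move $1-P_\Lambda$ onto $\chi(t/R)\Psi$, and discard $P_\Lambda$ by (ii) and \eqref{tail}. With \eqref{uw}, the result is
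\[
g(\sigma/R)^p\Big[\Re\int_\R\int_\Sigma\chi(t/R)F(w)\bar\Psi+O(R^{C-cJ})\Big].
\]
For $J$ large these two evaluations contradict (iii). \epf

\noindent{\it Proof of Theorem \ref{main}}.\quad
Suppose that the first condition in \eqref{hyp} holds. Then $\|\psi_0\|_{H^1}\les\|\psi_0\|_{L^2}$. For small $n_0$, the conservation laws give
\[
e_1\|\psi_0\|_{L^2}^2-(e_1-e_0)|(\phi_0,\psi(t))|^2\le(\psi(t),H_0\psi(t))\le(e_1-\delta/2)\|\psi_0\|_{L^2}^2 .
\]
So the second condition holds, with a smaller $\delta$. We assume it from now on.

Let $u=\psi/\|\psi_0\|_{H^1}$, and let $u^*$ be a weak limit of $u(t_n+\cdot)$, $t_n\to\infty$. By Proposition \ref{cpt}(i), $u^*$ is nonradiative, and
\begin{equation}\label{conv}
u(t_n)-e^{it_n\Delta}u_+\to u^*(0)\quad\text{in }\dot H^1\cap L^r,\quad2<r\le6 .
\end{equation}
Hence the energy of $u^*$ equals that of $u$ minus $\frac12\|\nabla u_+\|_{L^2}^2$. It is the same for all limits.

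If $|(\phi_0,u^*(0))|\ge\delta/2$, then $u^*$ is a ground state standing wave, by Theorem \ref{rigid}. The energy of small ground states is strictly decreasing in the amplitude. So $|x_0(t)|$ has at most one limit value in $[\delta/2,\infty)$. Its limit values form an interval, which contains a number larger than $\delta$. Therefore $|x_0(t)|$ converges. Let $n_+$ be its limit times $\|\psi_0\|_{H^1}$. Let $\psi_+=\|\psi_0\|_{H^1}u_+$, and let $\theta(t)$ be a continuous argument of $x_0(t)$ for large $t$. The theorem follows from \eqref{conv}. \epf

\end{document}
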